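# Weak solutions of the three-dimensional stationary Hall-MHD system are smooth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $H^1$ weak solution of the stationary viscous resistive Hall-MHD system in three dimensions is smooth if the forces are smooth. No smallness, symmetry or local energy inequality is assumed. The best previous result for large data, due to Chae and Wolf, allowed a singular set of Hausdorff dimension one. Our result holds up to the boundary for two standard magnetic boundary conditions, and gives classical solutions for arbitrarily large forces.

## 1. Introduction

In an open set $\Omega\subset\mathbb R^3$, consider

$$-\Delta u+(u\cdot\nabla)u+\nabla p=j\times B+f,\tag{1}$$

$$\operatorname{curl}E=0,\qquad E:=j+j\times B-u\times B-g,\tag{2}$$

where $j=\operatorname{curl}B$ and $\operatorname{div}u=\operatorname{div}B=0$. A *weak solution* is a pair of divergence-free fields $u,B\in H^1_{\rm loc}(\Omega)$ satisfying (1)–(2) in distributions, for some $p$.

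For the *boundary value problem*, $\Omega$ is a bounded smooth domain with outer normal $n$, $u\in H_0^1(\Omega)$, $B\in H^1(\Omega)$, and one of the following conditions holds.

- **(PC)** Perfect conductor: $B\cdot n=0$ and $E\times n=0$. The latter means that $\int_\Omega E\cdot\operatorname{curl}\psi=0$ for all $\psi\in C^\infty(\overline\Omega)$.
- **(NF)** Normal field: $B\times n=0$.

We write $D_r(x)$ for an open ball, $D_r=D_r(0)$, and $B_{x,r}$ for the mean of $B$ on $D_r(x)$. The Morrey space $\mathcal M^{2,\lambda}(\Omega)$ is defined by $\int_{D_r(x)\cap\Omega}|g|^2\le Cr^\lambda$ for all balls. It contains $L^q$ when $\lambda=3-6/q$.

### Previous results

Stationary $H^1$ solutions of the three-dimensional Navier–Stokes and MHD equations are smooth by a classical bootstrap. This fails for (2), because the Hall term $\operatorname{curl}(j\times B)$ is quasilinear and $H^1$ is supercritical for it. To my knowledge, the best previous results are the following.

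- Chae and Wolf [3] treated *suitable* weak solutions, which satisfy a local energy inequality. For $f\in L^2_{\rm loc}$ and $g\in\mathcal M^{2,\lambda}_{\rm loc}$ with $\lambda>1$, they proved that $B$ is Hölder continuous outside a closed set of Hausdorff dimension at most one. They left full regularity open, and even the finiteness of the one-dimensional measure of this set.
- Chae and Wolf [4] proved full regularity for solutions depending on only two variables.
- Under (NF), Zeng [5] constructed weak solutions for arbitrary forces and $H^2$ solutions for small forces. Zeng and Zhang [6] proved Hölder and $H^2$ regularity *assuming* $B\in L^\infty$, and constructed solutions with Hölder continuous $B$ for small forces.

There is also a perturbative well-posedness theory; see [7] for a recent contribution.

### New results

**Theorem 1.** Let $u,B\in H^1_{\rm loc}(\Omega)$ be divergence free and satisfy (2), with $g\in\mathcal M^{2,\lambda}_{\rm loc}(\Omega)$ for some $\lambda>1$. Then $B$ is locally Hölder continuous. In the setting of either boundary value problem, if $g\in\mathcal M^{2,\lambda}(\Omega)$, then $B$ is Hölder continuous on $\overline\Omega$.

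**Theorem 2.** If $f,g\in C^\infty(\Omega)$, every weak solution of (1)–(2) is smooth in $\Omega$. If $f,g\in C^\infty(\overline\Omega)$, every weak solution of either boundary value problem is smooth on $\overline\Omega$.

**Theorem 3.** For every bounded smooth domain and all $f,g\in C^\infty(\overline\Omega)$, each boundary value problem has a solution $(u,p,B)\in C^\infty(\overline\Omega)$.

Thus the singular set of [3] is empty, and the boundedness hypothesis of [6] is automatic in smooth domains.

The condition $\lambda>1$ is sharp. In $D_{1/10}$, take $B=\operatorname{curl}\big(0,\,x_1\log\log(1/|x|),\,0\big)$. This field is unbounded, and $|\nabla B|\le C/(|x|\log(1/|x|))$. It solves (2) with $u=0$ and $g=j+j\times B\in L^3\subset\mathcal M^{2,1}$.

### Method

We start from the idea behind the blow-up criteria of Chae and Lee [1]. They treat the Hall equation at its own scaling, in which $B$ is dimensionless. They remove the top-order term by the cancellation $(j\times B)\cdot j=0$ (see also [2]), and they reach BMO at the cost of a logarithm.

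We apply this cancellation pointwise, on the level sets of the electric potential $\phi$. This shows that $\phi$ is bounded, and hence that $B$ lies in the critical space BMO. The size $M$ of the mean $B_{x,r}$ may still be of order $\log(1/r)$, which is too large for isotropic De Giorgi theory.

The main new step is to work on ellipsoids of length $r$ and width $r/M$, aligned with the mean field. We show that a large mean field forces the scaled energy to decay between these two scales. As a result, the oscillation of $\phi$ contracts on the ellipsoids by a factor independent of $M$.

Several ingredients come from elsewhere. The potential formulation appears in [6], and the electron velocity $u-j$ is exploited in [8]. Section 4 adapts the methods of De Giorgi and Moser to unbounded coefficients, in the manner of Trudinger [9]. The final passage from logarithmic growth to boundedness, and then to Hölder continuity, parallels [4].

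Besides standard linear theory, we use Adams' trace inequality [10]. If $1<s<3$, $s<t<\infty$, and an absolutely continuous measure satisfies $\mu(D_r(x))\le C_0r^{t(3/s-1)}$ for all balls, then

$$\|w\|_{L^t(\mu)}\le C(s,t,C_0)\|\nabla w\|_{L^s}\tag{3}$$

for compactly supported $w\in W^{1,s}(\mathbb R^3)$. Suprema and oscillations of measurable functions are essential ones.

## 2. The local structure

Assume the hypotheses of Theorem 1, and put $\delta=\min\{(\lambda-1)/2,\,1/2\}$. Fix an interior or boundary point $x_0$. In $\Omega$, set

$$J=j-u,\qquad K=J+u-g,\qquad G=|u|+|g|.$$

Then $\operatorname{div}J=0$ and $E=J\times B+K$.

**Interior points.** Take a ball $U\Subset\Omega$ centred at $x_0$. By (2), $E=\nabla\phi$ with $\phi\in W^{1,3/2}(U)$. To unify notation, put $d=0$ and $R=\pi=\mathrm{id}$.

**Boundary points.** Let $d$ be the signed distance to $\partial\Omega$, and let $R(x)=x-2d\nabla d$ be the reflection. Take $U=\{y+\tau n(y):y\in\Gamma,\ |\tau|<\varepsilon\}$, where $\Gamma\subset\partial\Omega$ is a small disc about $x_0$ and $\varepsilon$ is small. Define $\pi=\mathrm{id}$ on $U\cap\overline\Omega$ and $\pi=R$ on the rest of $U$.

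The matrix $P=DR$ differs by $O(|d|)$ from the orthogonal matrix $I-2\nabla d\otimes\nabla d$. In particular, $\pi$ is $2$-Lipschitz on balls in $U$. Extend $B$ to $U\setminus\Omega$ by

$$P^{-1}(B\circ R)\quad\text{under (PC)},\qquad -P^{-1}(B\circ R)\quad\text{under (NF)}.$$

The traces match, so $B\in H^1(U)$.

Under (PC), extend $J,K,G,E$ by zero. The extended $E$ is curl free in $\mathbb R^3$. Hence $E=\nabla\phi$ in $U$, with $\phi=0$ on $U\setminus\Omega$.

Under (NF), write $E=\nabla\phi$ in $U\cap\Omega$. Extend $\phi,J,K,G$ respectively by

$$\phi\circ R,\qquad |\det P|\,P^{-1}(J\circ R),\qquad P^T(K\circ R),\qquad 2G\circ R.$$

The conditions $B\times n=0$ and $u=0$ give $\int_\Omega J\cdot\nabla\zeta=0$ for all $\zeta\in C^\infty(\overline\Omega)$. By a change of variables, the extended $J$ is therefore divergence free in $U$. Since $\det P<0$ and

$$P^T(\xi\times\xi')=\det P\,(P^{-1}\xi)\times(P^{-1}\xi'),$$

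the relation $\nabla\phi=J\times B+K$ persists. Outside $\Omega$, $K$ differs by at most $G$ from $|\det P|^{-1}P^TPJ$. For small $\varepsilon$, the matrix $|\det P|^{-1}P^TP$ is within $1/2$ of $I$.

**Common properties.** From now on, "case (PC)" refers only to a boundary point with that condition. The field $J$ is divergence free in $U\cap\Omega$ in case (PC), and in $U$ otherwise. Put

$$h=|J|+G\in L^2(U),\qquad X=2+|B|.$$

In all cases, $\phi\in W^{1,3/2}(U)\subset L^3(U)$, and

$$\nabla\phi=J\times B+K,\qquad |K|\le2h,\qquad|\nabla\phi|\le Xh.\tag{4}$$

The Hall cancellation gives $J\cdot\nabla\phi=J\cdot K\ge\frac12|J|^2-G|J|$. Hence

$$J\cdot\nabla\phi\in L^1(U),\qquad h^2\le8J\cdot\nabla\phi+10G^2.\tag{5}$$

Since $u\in L^6$, for all balls we have

$$\int_{D_r(x)\cap U}G^2\le Cr^{1+2\delta}.\tag{6}$$

Finally,

$$|\operatorname{div}B|+|\operatorname{curl}B|\le C\big(h\circ\pi+|d||\nabla B|+|B|\big)\quad\text{in }U.\tag{7}$$

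This is immediate in $\Omega$. Outside $\Omega$, the derivative of the extension is $\pm P^{-1}(DB\circ R)P+O(|B|)$. Then (7) follows because orthogonal conjugation preserves the trace and the norm of the antisymmetric part.

We will combine (7) with the identity

$$\int\nabla B:\nabla\psi=\int\big(\operatorname{div}B\operatorname{div}\psi+\operatorname{curl}B\cdot\operatorname{curl}\psi\big),\qquad\psi\in H^1_0(U).\tag{8}$$

Throughout, $\beta:\mathbb R\to\mathbb R$ is nondecreasing, Lipschitz and piecewise $C^1$, with $\beta'=0$ at corners. Let $\zeta\in H^1\cap L^\infty$ have compact support in $U$. In case (PC), call $(\beta,\zeta)$ *admissible* if $\beta(0)=0$ or $\operatorname{supp}\zeta\subset\Omega$. In the other cases, every such pair is admissible.

**Lemma 4.** If $(\beta,\zeta)$ is admissible and $\beta(\phi)\nabla\zeta\in L^2$, then

$$\int\beta'(\phi)(J\cdot\nabla\phi)\zeta=-\int\beta(\phi)J\cdot\nabla\zeta.$$

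*Proof.* First let $\beta$ be bounded. Put $\chi_N=\min\{1,(2-|B|/N)_+\}$. By (4), $\chi_N\nabla\phi\in L^2$, so $\psi=\beta(\phi)\chi_N\zeta$ lies in $H^1_0(U)$. In case (PC), $\psi$ vanishes outside $\Omega$ and so lies in $H^1_0(U\cap\Omega)$. Thus $\int J\cdot\nabla\psi=0$.

The term containing $\nabla\chi_N$ is at most $CN^{-1}\|J\|_2\|\nabla B\|_2$, which tends to zero. The other terms converge by (5) and dominated convergence. For general $\beta$, truncate $\beta$ and use dominated convergence again. ∎

By (5) and Lemma 4, for $\eta\in C_c^\infty(U)$ with $(\beta,\eta^2)$ admissible,

$$\int\beta'(\phi)h^2\eta^2\le-16\int\beta(\phi)\,\eta\,J\cdot\nabla\eta+10\int\beta'(\phi)G^2\eta^2.\tag{9}$$

## 3. Higher integrability

**Proposition 5.** For every $q<\infty$, $B$ belongs to $L^q$ in a neighbourhood of $x_0$.

*Proof.* Put $V=\max\{|\phi|,X\}$ and $\kappa=1+2\delta$. For $b\ge1$, consider the statement

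$$(\mathrm I_b):\qquad V^{b+2}+V^bG^2\ \text{ is integrable near }x_0.$$

*Step 1: $(\mathrm I_b)$ implies that $V^bh^2+X^b|\nabla B|^2$ is integrable near $x_0$.*

Take a cutoff $\eta=\eta\circ R$ with small support, equal to one near $x_0$. Put $X_N=\min\{X,N\}$, and use $\psi=X_N^bB\eta^2$ in (8). We have

$$|B||\nabla X_N^b|\le bX_N^b|\nabla B|,\qquad \sum_i(B\cdot\partial_iB)\,\partial_iX_N^b\ge0.$$

Young's inequality therefore gives

$$\int X_N^b|\nabla B|^2\eta^2\le C_b\int X_N^b\big(|\operatorname{div}B|^2+|\operatorname{curl}B|^2\big)\eta^2+C_b\int X^{b+2}|\nabla\eta|^2,$$

with $C_b$ independent of $\eta$ and $N$. Insert (7). The term containing $d^2$ is absorbed if the support of $\eta$ is small enough. In the term containing $h\circ\pi$, change variables outside $\Omega$, using $X_N\le C\,X_N\circ R$. We obtain

$$\int X_N^b|\nabla B|^2\eta^2\le C_b\int X_N^bh^2\eta^2+C_b\int X^{b+2}(\eta^2+|\nabla\eta|^2).\tag{10}$$

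For $L\ge1$, put $Z=\max\{L|\phi|,X\}$ and $Z_N=\min\{Z,N\}$. By (4), $|\nabla Z_N|\le|\nabla B|+LNh$. Also, $|\phi|\le N$ almost everywhere on $\{\nabla Z_N\ne0\}$. So Lemma 4 applies with $\beta(\tau)=\tau$ and $\zeta=Z_N^b\eta^2$:

$$\int Z_N^b(J\cdot\nabla\phi)\eta^2=-b\int\phi Z_N^{b-1}(J\cdot\nabla Z_N)\eta^2-2\int\phi Z_N^b\eta\,J\cdot\nabla\eta.$$

We bound $-\phi Z_N^{b-1}J\cdot\nabla Z_N$ as follows.

- On $\{X<L|\phi|<N\}$, it equals $-Z^bJ\cdot\nabla\phi$, which is at most $2Z^bG^2$ by (5).
- On $\{L|\phi|\le X<N\}$, it is at most $L^{-1}X_N^bh|\nabla B|$.
- Elsewhere it vanishes almost everywhere.

Using (5), $X_N\le Z_N$ and Young's inequality, we get

$$\int Z_N^bh^2\eta^2\le\frac{C_b}{L^2}\int X_N^b|\nabla B|^2\eta^2+C_b\int\big(Z^bG^2\eta^2+Z^{b+2}|\nabla\eta|^2\big),$$

with $C_b$ independent of $L$. Insert (10), and fix $L$ so large that the resulting $h^2$ term is absorbed. Since $V\le Z\le LV$, the remaining terms are finite by $(\mathrm I_b)$. Letting $N\to\infty$ here and in (10) completes Step 1.

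*Step 2: $(\mathrm I_b)$ implies $(\mathrm I_{b'})$ for $b'=\min\{3b-2,\kappa b\}$.*

By (4), $|\nabla V^{b/2}|\le C_b(V^{b/2}h+X^{b/2}|\nabla B|)$. So $V^{b/2}\in H^1$ near $x_0$. Apply Sobolev's inequality, and (3) with $s=2$, $t=2\kappa$ and $d\mu=G^2\mathbf 1_Udx$. They show that $V^{3b}+V^{\kappa b}G^2$ is integrable near $x_0$.

*Step 3: starting the iteration.*

The function $Y=\max\{|\phi|^{1/2},X\}$ satisfies $|\nabla Y|\le h+|\nabla B|$, so $Y\in H^1$. Since $V\le Y^2$, the same two embeddings show that $V^3+V^\kappa G^2$ is integrable near $x_0$. In particular, $(\mathrm I_1)$ holds.

Step 1 now gives $X^{3/2}\in H^1$, so $X\in L^9$ near $x_0$. By (4), $\phi\in W^{1,18/11}\subset L^{18/5}$ there. Thus $(\mathrm I_b)$ holds for $b=\min\{\kappa,8/5\}>1$. From this value, the iteration in Step 2 tends to infinity. ∎

## 4. A scalar lemma

Fix the exponents

$$q=\frac6\delta,\qquad\frac1s=\frac12+\frac1q,\qquad t=\frac{2(1+2\delta)}{1+\delta}>2.$$

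Then $t(3/s-1)=1+2\delta$.

Let $\Lambda,\sigma>0$. Call $v\in W^{1,s}(D_1)$ a *$(\Lambda,\sigma)$-subsolution* if there are functions $a\ge1$ and $0\le\hat h,\hat G\in L^2(D_1)$ with the following properties. First,

$$|\nabla v|\le a\hat h,\qquad\|a\|_{L^q(D_1)}\le\Lambda,\qquad\int_{D_\rho(y)\cap D_1}\hat G^2\le\sigma^2\rho^{1+2\delta}\ \text{ for all balls}.$$

Second, for all $\eta\in C_c^\infty(D_1)$ and all $\beta$ vanishing on $(-\infty,0]$,

$$\int\beta'(v)\hat h^2\eta^2\le16\int|\beta(v)|\,a\hat h\,|\eta||\nabla\eta|+10\int\beta'(v)\hat G^2\eta^2.\tag{11}$$

**Lemma 6.** Let $v$ be a $(\Lambda,\sigma)$-subsolution.

(a) The function $v$ is bounded above on $D_{1/2}$.

(b) If $S=\sup_{D_1}v_+<\infty$ and $|\{v\le0\}\cap D_{3/4}|\ge c_0>0$, then

$$\sup_{D_{1/2}}v_+\le\gamma_0(S+\sigma),\qquad\gamma_0=\gamma_0(\delta,\Lambda,c_0)<1.$$

*Proof.* Dividing $v,\hat h,\hat G$ by $\sigma$, assume $\sigma=1$. Let $d\mu=(a^2+\hat G^2)\mathbf 1_{D_1}dy$. Hölder's inequality gives $\int_{D_\rho(y)\cap D_1}a^2\le C\min\{\rho,1\}^{3-\delta}$. Hence $\mu(D_\rho(y))\le C\rho^{1+2\delta}$, and (3) applies.

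Suppose that $0\le w\in W^{1,s}(D_1)$ satisfies, for all $k\ge0$ and $\eta\in C_c^\infty(D_1)$,

$$\int a^{-2}|\nabla(w-k)_+|^2\eta^2\le C\int_{\{w>k\}}\big(1+(w-k)^2\big)(\eta^2+|\nabla\eta|^2)\,d\mu.\tag{12}$$

We claim that

$$\sup_{D_{1/2}}w\le C\big(1+\|w\|_{W^{1,s}(D_{3/4})}\big).\tag{13}$$

By (3) and Hölder's inequality,

$$\|\eta(w-k)_+\|_{L^t(\mu)}^2\le C\Lambda^2\big\|a^{-1}\nabla\big(\eta(w-k)_+\big)\big\|_2^2.$$

This is at most a constant times the right side of (12). For $k\ge1$, put

$$\rho_i=\tfrac12+2^{-i-3},\qquad k_i=k(1-2^{-i}),\qquad y_i=k^{-2}\int_{D_{\rho_i}}(w-k_i)_+^2\,d\mu.$$

Then $\mu_i:=\mu(\{w>k_{i+1}\}\cap D_{\rho_i})\le4^{i+1}y_i$. Using a cutoff between $D_{\rho_{i+1}}$ and $D_{\rho_i}$, we find

$$y_{i+1}\le C\mu_i^{1-2/t}\,4^i(\mu_i+y_i)\le C\,64^i\,y_i^{2-2/t}.$$

Since $2-2/t>1$, we have $y_i\to0$ if $y_0$ is below a fixed constant. By (3), $y_0\le Ck^{-2}\|w\|_{W^{1,s}(D_{3/4})}^2$. This proves (13).

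For (a), take $\beta(\tau)=(\tau-k)_+$ in (11). Young's inequality gives (12) for $w=v_+$.

For (b), put

$$\Psi(\tau)=\log\frac{S+1}{S+1-\tau_+}\quad(\tau\le S),\qquad w=\Psi(v).$$

We may assume $S>0$. On $(0,S]$ we have $0<\Psi'\le1$ and $\Psi''=(\Psi')^2$. The next two choices of $\beta$ are defined on $(0,S]$, and extended by zero to the left and affinely to the right.

First take $\beta=\Psi'-\Psi'(0+)$. Then $\beta'=(\Psi')^2$ and $0\le\beta\le\Psi'$. So (11) gives

$$\int_{D_{3/4}\cap\{v>0\}}\Psi'(v)^2\hat h^2\le C.$$

Hence $\|\nabla w\|_{L^s(D_{3/4})}\le C$. Since $w$ vanishes on a subset of $D_{3/4}$ of measure at least $c_0$, Poincaré's inequality gives $\|w\|_{W^{1,s}(D_{3/4})}\le C$.

Next take $\beta=(\Psi-k)_+\Psi'$. On $\{\Psi>k\}$ we have $\beta'=(1+\Psi-k)(\Psi')^2$. So (11) gives

$$\int_{\{w>k\}}\Psi'(v)^2\hat h^2\eta^2\le C\int a^2(w-k)_+^2|\nabla\eta|^2+C\int_{\{w>k\}}(1+w-k)\hat G^2\eta^2.$$

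This implies (12). By (13), $w\le C_*$ on $D_{1/2}$, which is (b) with $\gamma_0=1-\exp(-C_*)$. ∎

## 5. Scale-invariant bounds

By Proposition 5, $X\in L^q$ on a ball centred at $x_0$. Rescale that ball to $D_1$. By (4) and (9), both $\phi$ and $-\phi$ become subsolutions, with $a=X$. (For $-\phi$, use $-\beta(-\tau)$ in (9).) Lemma 6(a) shows that **$\phi$ is bounded near $x_0$.**

From now on, all centres lie in a small fixed neighbourhood of $x_0$, and all radii are below a small fixed number. We decrease these finitely many times. Constants may depend on the solution and on $x_0$, but not on the centres or radii. Define

$$\omega(x,r)=\operatorname*{osc}_{D_r(x)}\phi,\qquad\mathcal J(x,r)^2=\frac1r\int_{D_r(x)}h^2,\qquad\mathcal E(x,r)^2=\frac1r\int_{D_r(x)}|\nabla B|^2.$$

**Lemma 7.** We have

$$\mathcal J(x,r)\le C\omega(x,2r)+Cr^\delta,\tag{14}$$

$$\mathcal E(x,r/2)\le\tfrac34\mathcal E(x,r)+C\mathcal J(\pi x,2r)+Cr^{1/2}.\tag{15}$$

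*Proof.* Use (9) with $\beta(\tau)=\tau-c$ and a cutoff between $D_r(x)$ and $D_{2r}(x)$. In case (PC) with $D_{2r}(x)\not\subset\Omega$, take $c=0$. Otherwise take $c=\inf_{D_{2r}(x)}\phi$. In both cases the pair is admissible, and $|\phi-c|\le\omega(x,2r)$ on $D_{2r}(x)$. Young's inequality and (6) give (14).

Let $B'$ be harmonic in $D_r(x)$ with $B-B'\in H_0^1(D_r(x))$. By subharmonicity of $|\nabla B'|^2$ and the Dirichlet principle,

$$\int_{D_{r/2}(x)}|\nabla B'|^2\le\frac18\int_{D_r(x)}|\nabla B|^2.$$

By (8), $\|\nabla(B-B')\|_2\le C(\|\operatorname{div}B\|_2+\|\operatorname{curl}B\|_2)$ on $D_r(x)$. Now use (7), the inclusion $\pi(D_r(x))\subset D_{2r}(\pi x)$, and $\|B\|_{L^2(D_r(x))}\le Cr\|B\|_{L^6(U)}$. This gives (15) with first coefficient $\frac12+C\sup_{D_r(x)}|d|$, which is at most $\frac34$ near $x_0$. ∎

Since $\phi$ is bounded, (14) and iteration of (15) give

$$\mathcal J(x,r)+\mathcal E(x,r)\le C.\tag{16}$$

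By Poincaré's inequality, $B$ is in BMO near $x_0$, and

$$|B_{x,\rho}-B_{x,r}|\le C\mathcal E(x,r)\qquad(r/2\le\rho\le r).\tag{17}$$

Telescoping and the John–Nirenberg inequality yield

$$|B_{x,r}|\le C\log\frac1r,\qquad\frac1{|D_r|}\int_{D_r(x)}|B-B_{x,r}|^q\le C.\tag{18}$$

## 6. Ellipsoids aligned with the mean field

Fix $x\in\overline\Omega$ near $x_0$ and a small $r$. Let $m=B_{x,r}$ if $|B_{x,r}|\ge1$, and otherwise let $m$ be any unit vector. Write $m=Me$ with $|e|=1$. Then

$$|m-B_{x,r}|\le2,\qquad M=M(x,r)=\max\{1,|B_{x,r}|\}\le C_1\log(1/r).\tag{19}$$

For $1/M\le\theta\le1$, define

$$A_\theta=e\otimes e+\theta(I-e\otimes e),\qquad T(z,\theta)=z+rA_\theta D_1.$$

Put $A=A_{1/M}$ and $a=3+|B-m|$. All constants below are independent of $M$ and $\theta$.

**Lemma 8.** We have $|A\nabla\phi|\le ah$. For $\eta\in C_c^\infty$ supported near $x_0$ with $(\beta,\eta^2)$ admissible,

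$$\int\beta'(\phi)h^2\eta^2\le16\int|\beta(\phi)|\,ah\,|\eta||A\nabla\eta|+10\int\beta'(\phi)G^2\eta^2.\tag{20}$$

*Proof.* By (4), $\nabla\phi=M\,J\times e+K'$, where $K'=K+J\times(B-m)$ satisfies $|K'|\le(a-1)h$. Thus $A\nabla\phi=J\times e+AK'$, which gives the first assertion.

Define the modified current

$$\widetilde J=J-M^{-1}e\times\nabla\phi=(J\cdot e)e-M^{-1}e\times K'.$$

Then $A^{-1}\widetilde J=(J\cdot e)e-e\times K'$, so $|\widetilde J\cdot\nabla\eta|\le ah|A\nabla\eta|$.

If $\Phi$ is a primitive of $\beta$, the field $\beta(\phi)\,e\times\nabla\phi=e\times\nabla\Phi(\phi)$ is divergence free. Its integral against $\nabla\eta^2$ therefore vanishes. So we may replace $J$ by $\widetilde J$ in (9), which proves (20). ∎

The BMO bound alone controls the average of $a$ on $T(x,1/M)$ only up to a factor $\log(2M)$. The next proposition removes this loss.

**Proposition 9.** For $T=T(x,1/M)$, we have $\displaystyle\frac1{|T|}\int_Ta^q\le C$.

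*Proof.* Let $z\in D_{2r}(x)$ and $1/M\le\theta\le1$. By volume comparison, a maximal $\theta r$-separated subset of $T(z,\theta)$ has at most $C/\theta$ points. The balls of radius $\theta r$ about these points cover $T(z,\theta)$, and their total volume is at most $C|T(z,\theta)|$. By (18),

$$\Big(\frac1{|T(z,\theta)|}\int_{T(z,\theta)}a^q\Big)^{1/q}\le C+C\sup_{y\in T(z,\theta)}|B_{y,\theta r}-m|.\tag{21}$$

The BMO bound gives $|B_{y,r}-m|\le C$ for $y\in D_{3r}(x)$. By (16) and (17), the right side of (21) is then at most $C\log(2/\theta)$.

Fix $\eta_0\in C_c^\infty(D_1)$ equal to one on $D_{1/2}$, and set $\eta(\xi)=\eta_0\big(r^{-1}A_\theta^{-1}(\xi-z)\big)$. Then $\eta=1$ on $D_{\theta r/2}(z)$. Since $\theta\ge1/M$, we also have $|A\nabla\eta|\le C/r$.

Apply (20) with $\beta(\tau)=\tau$. As $\phi$ is bounded, Young's inequality and (6) give

$$\int_{D_{\theta r/2}(z)}h^2\le\frac C{r^2}\int_{T(z,\theta)}a^2+Cr^{1+2\delta}\le Cr\theta^2\log^2(2/\theta)+Cr^{1+2\delta}.$$

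By (19), $r^{2\delta}\le CM^{-2}\le C\theta^2$. Therefore

$$\mathcal J(z,\theta r/2)^2\le C\theta\log^2(2/\theta)\le C\theta^{1/2}.$$

Together with (16), this proves

$$\mathcal J(z,\rho)\le C(\rho/r)^{1/4}\qquad\text{for }z\in D_{2r}(x),\quad r/M\le\rho\le2r.\tag{22}$$

Now let $y\in D_r(x)$. Since $\pi x=x$, we have $\pi y\in D_{2r}(x)$. Choose $N\ge0$ with $2^N\le M<2^{N+1}$. Sum (15) over the radii $2^{-i}r$ with $0\le i<N$, and use (22):

$$\sum_{i=0}^N\mathcal E(y,2^{-i}r)\le4\mathcal E(y,r)+C\sum_{i\ge0}2^{-i/4}\le C.$$

By (17), $|B_{y,r/M}-B_{y,r}|\le C$, and hence $|B_{y,r/M}-m|\le C$. Inserting this into (21), with $z=x$ and $\theta=1/M$, finishes the proof. ∎

**Proposition 10.** There is $\gamma<1$, independent of $x$ and $r$, such that

$$\omega\Big(x,\frac r{4M(x,r)}\Big)\le\gamma\,\omega(x,r)+Cr^{\delta/2}.\tag{23}$$

*Proof.* For $y\in D_1$, write $\xi=x+rAy$ and set

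$$v(y)=\phi(\xi),\qquad\hat a(y)=a(\xi),\qquad\hat h(y)=rh(\xi),\qquad\hat G(y)=rG(\xi).$$

By Lemma 8, $|\nabla v|\le\hat a\hat h$, and (11) holds with weight $\hat a$ for every admissible pair. By Proposition 9, $\|\hat a\|_{L^q(D_1)}\le\Lambda$ for a fixed $\Lambda$.

The change of variables has Jacobian $r^3M^{-2}$, and it maps a ball of radius $\rho$ into a ball of radius $r\rho$. So (6) gives

$$\int_{D_\rho(y)\cap D_1}\hat G^2\le CM^2r^{2\delta}\rho^{1+2\delta}\le\sigma^2\rho^{1+2\delta},\qquad\sigma:=Cr^{\delta/2}.$$

*Case 1: we are not in case (PC), or $x+rAD_{1/2}\subset\Omega$.*

Every $\beta$ is then admissible with cutoffs supported in $D_{1/2}$. Let $c$ be the average of the supremum and infimum of $v$ on $D_{1/2}$. Both functions $y\mapsto\pm(v(y/2)-c)$ are $(C\Lambda,C\sigma)$-subsolutions. One of them is nonpositive on at least half of $D_{3/4}$. Lemma 6(b) gives

$$\operatorname*{osc}_{D_{1/4}}v\le\frac{1+\gamma_0}2\operatorname*{osc}_{D_{1/2}}v+C\sigma.$$

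*Case 2: we are in case (PC), and $x+rAD_{1/2}\not\subset\Omega$.*

Since $x\in\overline\Omega$, there is $y_*\in D_{1/2}$ with $\xi_*=x+rAy_*\in\partial\Omega$. Let $n$ be the outer normal there. By the uniform exterior ball condition, $\xi\notin\Omega$ whenever $(\xi-\xi_*)\cdot n>C|\xi-\xi_*|^2$.

Suppose that $|y'|<1/4$ and $y'\cdot An>|An|/8$. Since $|An|\ge1/M$, (19) gives

$$rAy'\cdot n>\frac r{8M}>Cr^2$$

for small $r$. Hence $\xi_*+rAy'\notin\Omega$, and $v(y_*+y')=0$. So $v$ vanishes on a subset of $D_{3/4}$ of fixed positive measure.

Both $v$ and $-v$ are $(\Lambda,\sigma)$-subsolutions, because that definition involves only functions with $\beta(0)=0$. Apply Lemma 6(b) to both and add the results:

$$\operatorname*{osc}_{D_{1/2}}v\le\gamma_0\Big(\sup_{D_1}v_++\sup_{D_1}v_-\Big)+2\sigma=\gamma_0\operatorname*{osc}_{D_1}v+2\sigma.$$

In either case, (23) follows from $D_{r/(4M)}(x)\subset x+rAD_{1/4}$ and $x+rAD_1\subset D_r(x)$. ∎

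## 7. Proofs of the theorems

### Proof of Theorem 1

Fix a small $r_0$, and define

$$\ell_k=\log(1/r_k),\qquad r_{k+1}=\frac{r_k}{4C_1\ell_k}.$$

Then $r_k\le4^{-k}r_0$. By (19) and (23), there is $\gamma_1<1$ such that $\omega(x,r_k)\le C\gamma_1^k$, uniformly for $x\in\overline\Omega$ near $x_0$.

Also $\ell_{k+1}=\ell_k+\log(4C_1\ell_k)\le\ell_k+C\sqrt{\ell_k}$. Hence $\sqrt{\ell_{k+1}}\le\sqrt{\ell_k}+C$, and $\ell_k\le C(1+k)^2$. It follows that

$$\int_0^{r_0}\omega(x,r)\frac{dr}r\le\sum_{k\ge0}\omega(x,r_k)\,\ell_{k+1}\le C.$$

By (14) and the monotonicity of $\omega$, we get $\sum_i\mathcal J(x,2^{-i}r_0)\le C$. Summing (15) gives $\sum_i\mathcal E(x,2^{-i}r_0)\le C$. By (17), $M(x,r)$ is therefore bounded by a constant $M_0$ independent of $x$ and $r$.

Now (23) gives

$$\omega\big(x,r/(4M_0)\big)\le\gamma\,\omega(x,r)+Cr^{\delta/2}.$$

Iterating, we obtain $\omega(x,r)\le Cr^\alpha$ for some $\alpha>0$. Decrease $\alpha$ so that $\alpha\le\delta$ and $2^{-\alpha}>3/4$. Then (14) gives $\mathcal J(x,r)\le Cr^\alpha$ for $x\in\overline\Omega$ near $x_0$. By (15),

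$$\mathcal E(z,r)\le Cr^\alpha\qquad\text{for all }z\text{ near }x_0.$$

Morrey's Dirichlet growth theorem shows that $B\in C^{0,\alpha}$ near $x_0$. The point $x_0$ was arbitrary, and the global statement follows by compactness of $\overline\Omega$. ∎

### Proof of Theorem 2

We use three classical linear facts, each valid in the interior and up to a smooth boundary. Here $k\ge0$ and $0<\alpha<1$.

1. An $H^1$ solution of the Stokes system, with zero boundary values in the boundary case, lies in $W^{2,b}$ if the force lies in $L^b$, $1<b<\infty$. It lies in $C^{k+2,\alpha}$ if the force lies in $C^{k,\alpha}$ [11, Ch. IV].
2. Let $\mathsf a$ be uniformly elliptic, not necessarily symmetric, and let $\mathsf a,F\in C^{k,\alpha}$. An $H^1$ solution of $\operatorname{div}(\mathsf a\nabla\phi+F)=0$, with zero Dirichlet data or zero normal flux in the boundary case, lies in $C^{k+1,\alpha}$ [12, Ch. 3].
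3. An $H^1$ field whose divergence and curl lie in $C^{k,\alpha}$, with zero normal or zero tangential trace in the boundary case, lies in $C^{k+1,\alpha}$ [13, Chs. 6–7].

In the interior case, all spaces below are local.

The Stokes force $f+j\times B-(u\cdot\nabla)u$ lies in $L^{3/2}$, so $u\in W^{2,3/2}\subset W^{1,3}$. By Theorem 1, $B$ is bounded, so the force now lies in $L^2$. Thus $u\in H^2$, and $u,B\in C^{0,\alpha}$ for some $0<\alpha\le1/2$. By (4), each local potential $\phi$ lies in $H^1$.

Let $\mathsf a(B)$ be the inverse of the linear map $\xi\mapsto\xi+\xi\times B$. It depends smoothly on $B$, and

$$\mathsf a(B)\xi\cdot\xi=|\mathsf a(B)\xi|^2\ge\frac{|\xi|^2}{1+|B|^2}.$$

In $\Omega$ we have

$$J=\mathsf a(B)(\nabla\phi+g-u),\qquad\operatorname{div}J=0.$$

On the boundary, $\phi=0$ under (PC), and $J\cdot n=0$ under (NF).

Suppose that $u,B\in C^{k,\alpha}$. Fact 2 gives $\phi\in C^{k+1,\alpha}$. Hence $\operatorname{curl}B=J+u\in C^{k,\alpha}$, and Fact 3 gives $B\in C^{k+1,\alpha}$.

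If $k=0$, the Stokes force now lies in $L^6$, so $u\in W^{2,6}\subset C^{1,\alpha}$. If $k\ge1$, it lies in $C^{k-1,\alpha}$, so $u\in C^{k+1,\alpha}$. By induction, $u$ and $B$ are smooth. By (1), so is $p$. ∎

### Proof of Theorem 3

By Theorem 2, it suffices to construct a weak solution. We use the usual Galerkin method, as in [5].

Consider the divergence-free $H^1$ fields with $B\cdot n=0$ under (PC), or with $B\times n=0$ under (NF). The curl-free fields among them are smooth and form a finite-dimensional space. Let $\mathcal X$ be its $L^2$-orthogonal complement within these fields. On $\mathcal X$ we have $\|B\|_{H^1}\le C\|\operatorname{curl}B\|_2$ [13, Chs. 5–6].

The test fields for (2) are $C^\infty(\overline\Omega)$ under (PC), and $C_c^\infty(\Omega)$ under (NF). Each has the same curl as a smooth element of $\mathcal X$. To see this, subtract the gradient of the solution of a Neumann or Dirichlet problem, respectively, and then project onto $\mathcal X$.

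Choose increasing finite-dimensional subspaces of

$$\{u\in C_c^\infty(\Omega):\operatorname{div}u=0\}\times\big(\mathcal X\cap C^\infty(\overline\Omega)\big)$$

whose union is dense in this space for the $C^1$ norm. When the Galerkin equations are tested with $(u,B)$, the convection and Hall terms vanish, and the two coupling terms cancel. What remains is

$$\|\nabla u\|_2^2+\|\operatorname{curl}B\|_2^2-\int_\Omega(f\cdot u+g\cdot\operatorname{curl}B).$$

This is positive outside a fixed ball of $H^1\times H^1$. Brouwer's theorem therefore gives Galerkin solutions bounded in $H^1$.

A subsequence converges weakly in $H^1$ and strongly in $L^4$. This suffices to pass to the limit in every quadratic term against a $C^1$ test field. De Rham's theorem supplies the pressure. The limit is a weak solution, and it is smooth by Theorem 2. ∎
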